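\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\Piv}{\mathcal P}
\newcommand{\half}{\tfrac12}

\title{Roughening of two-dimensional integer-valued\\ surfaces with convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an integer-valued random surface on $\Z^2$ with an even convex nearest-neighbor potential $V$ is delocalized whenever $V(M)\le V(0)+1$, where $M$ is an absolute constant. In particular, uniformly random Lipschitz functions on $\Z^2$ with a large Lipschitz constant are delocalized, and every finite even convex potential has a rough phase at high temperature. The main step is a version, for these non-Gaussian surfaces, of the height gap of Schramm and Sheffield.
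\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result}

At low temperature, an integer-valued random surface over $\Z^2$ stays close to a single level. At high temperature it is expected to be rough, whatever the interaction between neighboring heights. We confirm this for all even convex interactions. Earlier work is reviewed in Section~\ref{ss.history}.

A {\bf potential} is an even convex function $V:\Z\to[0,\infty]$ with $V(0)=0$ and $V(t)\to\infty$ as $|t|\to\infty$. For a finite set $D\subset\Z^2$, let $\mu_D$ be the probability measure on functions $h:\Z^2\to\Z$ vanishing outside $D$ whose weights are proportional to
\begin{equation}\label{e.weight}
\exp\Bigl(-\sum_{xz}V\bigl(h(x)-h(z)\bigr)\Bigr).
\end{equation}
The sum is over the edges with an endpoint in $D$. If $V$ is $0$ on $[-m,m]$ and $\infty$ elsewhere, then $h$ is a {\bf uniform $m$-Lipschitz function}. Write $\Lambda_R=[-R,R]^2\cap\Z^2$.

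\begin{theorem}\label{t.main}
Let $M=10^{14}$, and let $V$ be a potential with $V(M)\le1$. Then the surface is delocalized: for every $K<\infty$,
\[
\lim_{R\to\infty}\frac1{|\Lambda_R|}\sum_{x\in\Lambda_R}\mu_{\Lambda_R}\bigl[|h(x)|\le K\bigr]=0 .
\]
\end{theorem}

\begin{corollary}
Uniform $m$-Lipschitz functions on $\Z^2$ are delocalized for all $m\ge M$. If $V$ is any finite potential, then the surface with potential $\beta V$ is delocalized for all sufficiently small $\beta>0$. This includes $V(t)=|t|^p$ for every $p\ge1$.
\end{corollary}

We have made no attempt to optimize $M$.

\subsection{Exploration and the height gap}

Schramm and Sheffield~\cite{SS} studied what the discrete Gaussian free field looks like once a zero contour has been explored. The rest of the field does not see the height $0$ along the contour. It sees $-\lambda$ on one side and $\lambda$ on the other, where $\lambda$ is of the order of a typical increment. Their analysis begins with the Markov property and with bounds showing that the heights next to the contour are neither very large nor very small \cite[Lemma 3.1]{SS}.

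For an integer-valued surface, such a gap can be compared with the spacing between the integers. A cluster of $\{h\ge1\}$ is bordered by heights that are at most $0$. If $V$ is nearly flat over a long range, the gap suggests that this border acts like a height well below $0$. A localized surface centered at $0$ cannot be enclosed by such borders, so $\{h\ge1\}$ must be well connected. The same goes for $\{h\le-1\}$, and the plane has no room for both.

For general $V$ there is no harmonic extension with which to define an effective boundary height. We express the gap by a comparison instead. There is a bond percolation on $\{h\ge0\}$ whose clusters have borders that act like a height at most $-\half$, by an exact reflection symmetry. We prove that $\{h\ge1\}$ is at least as well connected as this percolation. The difficulty is to bound the heights next to a pivotal vertex. The linear maximum principle used in~\cite{SS} is not available, and we replace it by a stopping time argument based on log-concavity.

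\subsection{Background and prior delocalization results}\label{ss.history}

Fr\"ohlich and Spencer~\cite{FS} proved delocalization at high temperature for $V(t)=\beta t^2$ and $V(t)=\beta|t|$. Sheffield~\cite{Sh} developed a general theory for convex potentials. It shows that there is a single zero-slope phase, but does not decide whether that phase is rough.

The closest earlier result is due to Lammers~\cite{La}. He proved delocalization for every potential with $V(1)\le\log2$, on periodic planar graphs of maximum degree three. The degree restriction excludes $\Z^2$. On graphs of higher degree, delocalization has been obtained for potentials with extra structure: super-Gaussian potentials~\cite{LO}, mixtures of Gaussians~\cite{AHPS}, and duals of spin systems~\cite{EL}. Among the potentials $\beta|t|^p$, these classes contain only those with $p\le2$, and they do not contain the Lipschitz potentials.

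Particular hard-core models have been treated by other methods. These include graph homomorphisms on $\Z^2$~\cite{CPST} and $1$-Lipschitz functions on the triangular lattice~\cite{GM}. Gaussian scaling limits have recently been obtained for the six-vertex model~\cite{DKLM}, for $1$-Lipschitz functions on the triangular lattice~\cite{OA1}, and for the discrete Gaussian model throughout its rough phase~\cite{OA2}. For real-valued Lipschitz functions, delocalization is a theorem of Mi\l o\'s and Peled~\cite{MP}. To our knowledge, delocalization on $\Z^2$ was not previously known for uniform $m$-Lipschitz functions with any $m\ge2$, nor for $\beta|t|^p$ with $p>2$.

Besides the height gap, we borrow the following ideas. Percolation is deduced from a symmetry of the field as in Bricmont, Lebowitz and Maes~\cite{BLM}. The bond percolation is a variant of the reflection clusters of \cite{Sh,CP,La,LO} and of Lupu's metric graph clusters~\cite{Lu}. For the Gaussian free field in dimension at least three, Drewitz, Pr\'evost and Rodriguez~\cite{DPR} passed from metric graph clusters at a negative level to ordinary clusters at a positive level, by a different method. Our comparison uses a differential inequality in the manner of Aizenman and Grimmett~\cite{AG}, and the last step is a form of Zhang's four-arc argument.

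\subsection{Precise statement of the results}

A {\bf Gibbs measure} is a law on functions $h:\Z^2\to\Z$ with $V(h(x)-h(z))<\infty$ on every edge, such that for every finite $D$ the conditional law given the heights outside $D$ is proportional to~\eqref{e.weight}. It has {\bf finite energy} if $V(h(x)-h(z))$ is integrable for every edge. Theorem~\ref{t.main} will follow from:

\begin{theorem}\label{t.gibbs}
If $V(M)\le1$, then there is no translation invariant Gibbs measure of finite energy.
\end{theorem}

We now state the height gap. Given $h$, define the {\bf reflection percolation} as follows. An edge with a negative endpoint is closed. Every other edge $xz$ is independently closed with probability
\[
\half\exp\bigl(V(h(x)-h(z))-V(h(x)+h(z)+1)\bigr),
\]
and open otherwise.

A {\bf domain} is a finite set $D$ such that $D$ and $\Z^2\smallsetminus D$ are both connected. Let $\partial D$ be the set of edges with exactly one endpoint in $D$. The duals of these edges form a simple cycle, so $\partial D$ is cyclically ordered. For $I,J\subset\partial D$, a {\bf crossing} from $I$ to $J$ is a path that begins with an edge of $I$, ends with an edge of $J$, and has all its other edges inside $D$.

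\begin{theorem}[Height gap]\label{t.gap}
Suppose that $V(M)\le1$. Let $D$ be a domain, and let $I_1,I_2,I_3,I_4$ be a partition of $\partial D$ into nonempty consecutive arcs. Under $\mu_D$, the probability of a crossing from $I_1$ to $I_3$ with $h\ge1$ at all its vertices in $D$ is at least the probability of an open crossing from $I_1$ to $I_3$ in the reflection percolation.
\end{theorem}

\subsection{Outline}

Section~\ref{s.prelim} collects general facts and states the two substantial results that we quote. Section~\ref{s.gap} proves Theorem~\ref{t.gap}; it takes place in a fixed domain and uses neither quoted result. Section~\ref{s.deloc} deduces Theorems~\ref{t.gibbs} and~\ref{t.main}.

\section{Preliminaries}\label{s.prelim}

\subsection{Some properties of convex models}

Extend $V$ to $\R$ by linear interpolation, with the value $\infty$ outside the convex hull of $\{V<\infty\}$. A {\bf convex model} on a finite set $A\subset\Z^2$ is a law on $\Z^A$ with weights proportional to $e^{-H}$, where
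\[
H(h)=\sum_{xz\subset A}V\bigl(h(x)-h(z)\bigr)+\sum_{x\in A}U_x\bigl(h(x)\bigr)
\]
and each $U_x:\Z\to[0,\infty]$ is convex. A {\bf tether} with {\bf center} $c\in\half\Z$ is a function $W(\cdot-c)$, where $W:\R\to[0,\infty]$ is even and convex, tends to $\infty$, and has $W(\half)<\infty$. For example, a neighbor of $x$ outside $A$ with known height $b$ contributes the tether $V(\cdot-b)$ to $U_x$.

The following facts are well known; see \cite[Chapter 8]{Sh}.

\begin{lemma}[Convex models]\label{l.convex}
\begin{enumerate}
\item A convex model is positively associated.
\item Suppose that each $U_x$ is a sum of tethers with centers at most $c\in\half\Z$. Then the model is stochastically dominated by the one in which all centers are moved to $c$, and the latter is invariant under $h\mapsto2c-h$. If the centers are at least $c$, the domination is reversed.
\item Let $w\in A$, and suppose that the sums $Z(t)=\sum_{h:\,h(w)=t}e^{-H(h)}$ are finite. Then $Z$ is log-concave: its support is an interval, and $Z(t-1)Z(t+1)\le Z(t)^2$.
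\end{enumerate}
\end{lemma}

\begin{proof}
Convexity of $V$ gives $H(a\vee b)+H(a\wedge b)\le H(a)+H(b)$, so 1 is the FKG inequality. For $c'\le c$ and $s>t$, convexity gives
\[
W(t-c')+W(s-c)\le W(s-c')+W(t-c).
\]
Thus Holley's criterion gives 2.

For 3, note that the edge terms are unchanged when a constant is added to $h$. Together with convexity of the $U_x$, this gives
\[
H\bigl((a-1)\vee b\bigr)+H\bigl(a\wedge(b+1)\bigr)\le H(a)+H(b).
\]
Taking $a(w)\ge b(w)+2$ shows that the support has no holes. Now apply the four functions theorem~\cite{AD} to
\[
e^{-H(h+1)}1_{\{h(w)=t\}},\quad e^{-H(h)}1_{\{h(w)=t-1\}},\quad
e^{-H(h)}1_{\{h(w)=t\}},\quad e^{-H(h+1)}1_{\{h(w)=t-1\}},
\]
with the third evaluated at the join and the fourth at the meet. Their sums are $Z(t+1)$, $Z(t-1)$, $Z(t)$ and $Z(t)$. The three classical inequalities extend from finite boxes in $\Z^A$ by taking limits.
\end{proof}

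\subsection{Assumptions and notation}\label{ss.notation}

We will refer to the following assumptions.
\begin{itemize}
\item[(V)] $V$ is a potential with $V(M)\le1$, where $M=10^{14}$.
\item[(D)] $D$ is a domain, $I_1,\dots,I_4$ are arcs as in Theorem~\ref{t.gap}, and $h$ has law $\mu_D$.
\end{itemize}
Set $N=10^9$ and $\eta=1/144$, and let
\begin{equation}\label{e.L}
L=\min\bigl\{t\in\Z,\ t\ge0:\ V(t+N+1)>V(t)+1\bigr\},
\end{equation}
with $\min\emptyset=\infty$. Under (V) we have $L\ge M-N$.

The reflection percolation belongs to a family with parameters $p\in[\tfrac14,\half]$ and $q\in[0,1]$. Each vertex of $D$ is {\bf marked} with probability $q$; the other vertices are never marked. Each edge $e$ is {\bf flagged} with probability $p$, and carries a uniform variable $u_e\in[0,1]$. These choices are independent of one another and of $h$.

A vertex $x$ is {\bf alive} if $h(x)\ge1$, or if $h(x)=0$ and $x$ is unmarked. Otherwise it is {\bf dead}. For an edge $e=xz$ with $h(x)\ge0$, set
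\begin{equation}\label{e.delta}
\delta_e=V\bigl(h(x)+\half+|h(z)+\half|\bigr)-V\bigl(h(x)-h(z)\bigr)\ge0 .
\end{equation}
This is $0$ if $h(z)<0$, and is symmetric in $x$ and $z$ otherwise. The edge is {\bf cut} if it is flagged and $u_e\le e^{-\delta_e}$. An edge is {\bf open} if both its endpoints are alive and it is not cut. The case $(p,q)=(\half,0)$ is the reflection percolation, which makes sense for any law of $h$.

By convexity, $\delta_e$ is nondecreasing in $h(x)$ and $h(z)$. Hence the set of open edges is increasing in $h$, and is monotone in each auxiliary variable. It is therefore positively associated whenever $h$ is.

\subsection{Gradient phases and planar percolation}

A {\bf gradient Gibbs measure} is defined like a Gibbs measure, but for functions modulo additive constants. The next theorem is used only in Proposition~\ref{p.sym}.

\begin{theorem}[Sheffield {\cite[Chapters 6, 8 and Theorem 9.1.1]{Sh}}]\label{t.sheffield}
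Let $V$ be a potential with $V(1)<\infty$. There is exactly one translation ergodic gradient Gibbs measure on $\Z^2$ with finite energy and mean gradient zero. It is extremal among gradient Gibbs measures.
\end{theorem}

Let $\mathcal H(m,n)$ be the event that an open path crosses $[-m,m]\times[-n,n]$ from left to right.

\begin{theorem}[K\"ohler-Schindler and Tassion \cite{KT}]\label{t.rsw}
For every $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ with the following property. For every positively associated bond percolation on $\Z^2$ that is invariant under the automorphisms of $\Z^2$, and every $n\ge1$,
\[
\PP[\mathcal H(\rho n,n)]\ge\psi_\rho\bigl(\PP[\mathcal H(n,\rho n)]\bigr).
\]
\end{theorem}

\begin{lemma}[Circuits]\label{l.circuits}
Suppose that such a percolation is translation ergodic and has an infinite cluster with positive probability. Then each of the following has probability tending to $1$ as $n\to\infty$: the event $\mathcal H(n,n)$; an infinite open path starting in $\Lambda_n$; an open circuit in $\Lambda_{4n}\smallsetminus\Lambda_n$ surrounding $\Lambda_n$.
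\end{lemma}

\begin{proof}
By ergodicity there is almost surely an infinite cluster, which gives the second claim. Suppose that $\PP[\mathcal H(n,n)]\le1-c$ for infinitely many $n$, with $c>0$. Apply Theorem~\ref{t.rsw} and positive association to the dual percolation. For these $n$, a dual circuit surrounds $\Lambda_n$ with probability bounded away from zero. Then with positive probability every $\Lambda_n$ is so surrounded, and there is no infinite cluster. This contradiction proves the first claim. By Theorem~\ref{t.rsw}, rectangles of any fixed shape are then crossed with probability tending to $1$. Four such crossings make a circuit.
\end{proof}

\section{The height gap in a finite domain}\label{s.gap}

\subsection{An a priori estimate}

We begin with a lemma about a single height whose neighbor is at height zero. If this height has a fair chance of being nonpositive, then it is unlikely to reach the range where $V$ is steep.

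\begin{lemma}[Steep tail]\label{l.tail}
Assume {\rm(V)}. Let $\rho$ be a probability measure on $\Z$ proportional to $e^{-V}Z$, where $Z$ is log-concave. If $\rho(-\infty,0]\ge1/8$, then $\rho[L,\infty)<\eta/2$.
\end{lemma}

\begin{proof}
We may assume that $\rho[L,\infty)>0$. Then the support of $\rho$ contains $[0,L]\cap\Z$. Set $k=M/2$ and $g(t)=\log(\rho(t+1)/\rho(t))$. The function $g$ is nonincreasing on the support. Hence $\rho(t)\le e^{-kg(k)}\rho(t+k)$ for $t\le0$. Summing over these $t$ gives $1/8\le e^{-kg(k)}$, and so
\begin{equation}\label{e.slope}
g(t)\le3/k\qquad\text{for }t\ge k .
\end{equation}
Let $t\ge L$ and $0\le j\le k/2$. Since $L-k/2\ge k$, \eqref{e.slope} gives $\rho(t-j)\ge e^{-3/2}\rho(t)$. Summing over $j$ yields
\begin{equation}\label{e.atom}
\rho(t)\le9/k\qquad\text{for }t\ge L .
\end{equation}

By convexity, $V(k+1)-V(k)\le V(M)/(M-k)\le1/k$. Therefore $\log(Z(t+1)/Z(t))\le4/k$ for $t=k$, and hence for all $t\ge k$. For $t\ge L+N$ in the support of $\rho$, \eqref{e.L} and convexity give $V(t+1)-V(t)\ge1/(N+1)$. For these $t$,
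\[
g(t)\le\frac4k-\frac1{N+1}\le-\frac1{2(N+1)} .
\]
Combining this with~\eqref{e.atom}, we get
\[
\rho[L,\infty)\le\frac9k\bigl(N+4(N+1)\bigr)<10^{-3}<\eta/2 .\qedhere
\]
\end{proof}

\subsection{Revealing the surface}\label{ss.reveal}

We will uncover the configuration in a finite set by a sequence of queries. The answers obtained so far form the {\bf history}. A vertex is {\bf known} if the history determines its height. The vertices outside the finite set are known from the start. There are three kinds of queries.

\medskip\noindent{\bf (Q1) Bisecting an unknown vertex $z$.}
Let $u_z$ be an additional independent uniform variable in $[0,1)$. Ask whether $h(z)+u_z$ exceeds its conditional median. Repeat this query until $z$ is known, which almost surely takes finitely many steps. Each answer has conditional probability $\half$. At each stage we have learned that $h(z)+u_z$ lies in some interval $J$. This multiplies the weight by the length of $[h(z),h(z)+1)\cap J$, a log-concave function of $h(z)$.

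\medskip\noindent{\bf (Q2) Testing an edge $e=xz$, with $x$ known and alive and $z$ unknown.}
Ask whether $e$ is cut.
\begin{itemize}
\item If it is, the weight is multiplied by $pe^{-\delta_e}$, a nonincreasing function of $h(z)$. By~\eqref{e.delta}, the effect is to replace the tether $V(\cdot-h(x))$ at $z$ by
\[
V\bigl(h(x)+\half+|\cdot+\half|\bigr),
\]
which is a tether with center $-\half$.
\item If it is not, the weight is multiplied by $1-pe^{-\delta_e}\in[\half,1]$. We then bisect $z$ at once. When $z$ becomes known, this factor becomes a constant.
\end{itemize}

\noindent{\bf (Q3) Inspecting known vertices.}
Ask whether a known vertex is marked, or whether an edge with two known endpoints is open. This does not affect the law of the unknown heights.

\medskip
Consequently, the conditional law of the unknown heights is always a convex model, except during a bisection that follows a test. At those times it has a density between $\half$ and $2$ with respect to a convex model.

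To {\bf explore the cluster} of a set of known alive vertices, examine in turn each edge $xz$ with $x$ in the part of the cluster found so far. If $z$ is known, use (Q3). Otherwise test the edge, and if it is not cut, bisect $z$ and inspect its mark. Add $z$ to the cluster if the edge is open. When the exploration ends:
\begin{equation}\label{e.screen}
\parbox{0.85\textwidth}{every vertex that became known is in the cluster or is dead, and every edge from the cluster to an unknown vertex $z$ contributes a tether at $z$ with center $-\half$.}
\end{equation}

\subsection{Overshoot}

Assume (V) and (D). Fix $y\in D$, a neighbor $w\in D$ of $y$, and a sign $\sigma\in\{-1,1\}$. In this subsection and the next we condition on $h(y)=0$, regard $y$ as known, and never query an edge incident with $y$. Write $\PP_y$ for the conditional probability.

For every history $\F$,
\begin{equation}\label{e.alternative}
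\PP_y[\sigma h(w)\ge L\mid\F]\ge\eta\quad\Longrightarrow\quad
\PP_y[\sigma h(w)>0\mid\F]>3/4 .
\end{equation}
This is clear if $w$ is known. Otherwise, consider the convex model that is within a factor $2$ of the conditional law. The edge $wy$ contributes the term $V(h(w))$ to it. Apply part 3 of Lemma~\ref{l.convex} to the remaining terms. The sums $Z(t)$ are finite, as one sees by keeping only the edges of a spanning tree of the component of $w$. Hence the law $\rho$ of $\sigma h(w)$ in this model has the form required in Lemma~\ref{l.tail}. The hypothesis of~\eqref{e.alternative} gives $\rho[L,\infty)\ge\eta/2$. Thus $\rho(-\infty,0]<1/8$, and~\eqref{e.alternative} follows.

The next lemma says that an exploration which reaches $w$ is unlikely to find a steep value there. This holds however unlikely it is to reach $w$ at all.

\begin{lemma}[Overshoot]\label{l.over}
Start from a history $\F_0$ and make an almost surely finite sequence of further queries, ending with the history $\F_\infty$. If $\sigma=-1$, assume that {\rm(Q2)} is not used. Let $\mathcal S$ be the event that $w$ is known at the end and $\sigma h(w)>0$. Suppose that
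\[
\PP_y[\sigma h(w)>0\mid\F_0]\le\half,
\qquad\text{and}\qquad
\PP_y[\sigma h(w)>0\mid\F_\infty]\le\half\quad\text{off }\mathcal S .
\]
Then
\[
\PP_y[\mathcal S,\ \sigma h(w)\ge L\mid\F_0]\le4\eta\,\PP_y[\mathcal S\mid\F_0].
\]
\end{lemma}

The idea is to stop as soon as a steep value has conditional probability $\eta$. At that time a steep value is still unlikely, but $\mathcal S$ has become likely.

\begin{proof}
All probabilities are conditional on $\F_0$. Let $\F_j$ be the history after $j$ further queries, and set $X_j=\PP_y[\sigma h(w)\ge L\mid\F_j]$.

We have $X_{j+1}\le2X_j$. Indeed, with one exception, each answer either has conditional probability at least $\half$ or does not affect the heights. The exception is the answer that a tested edge is cut. In that case $\sigma=1$, and a convex model is reweighted by a nonincreasing function. Then $X_{j+1}\le X_j$ by positive association.

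Let $\tau=\inf\{j:X_j\ge\eta\}$. By~\eqref{e.alternative} we have $\tau>0$, and so $X_\tau\le2\eta$ on $\{\tau<\infty\}$. On this event, \eqref{e.alternative} and the assumption on $\F_\infty$ give
\[
\tfrac34<\PP_y[\sigma h(w)>0\mid\F_\tau]\le\half+\half\,\PP_y[\mathcal S\mid\F_\tau].
\]
Hence $\PP_y[\tau<\infty]\le2\,\PP_y[\mathcal S]$. On $\mathcal S\cap\{\sigma h(w)\ge L\}$ the final value of $X$ is $1$, so $\tau<\infty$. Therefore
\[
\PP_y[\mathcal S,\ \sigma h(w)\ge L]\le\EE_y\bigl[X_\tau1_{\{\tau<\infty\}}\bigr]\le4\eta\,\PP_y[\mathcal S].\qedhere
\]
\end{proof}

\subsection{Heights next to a pivotal vertex}

Form a planar graph $G$ from $D$, the edges inside $D$, and the edges of $I_1\cup I_3$. The outer endpoints of the edges of $I_1$ are merged into one vertex $s_1$, and those of $I_3$ into one vertex $s_3$. Both $s_1$ and $s_3$ have height $0$ and are alive. The edges of $I_2\cup I_4$ are not in $G$, but they still contribute tethers with center $0$.

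Let $\mathcal C$ be the event that an open path in $G$ joins $s_1$ to $s_3$. Draw an auxiliary edge from $s_1$ to $s_3$ outside $D$, and let $f_2$ and $f_4$ be the faces on its two sides. By planar duality, $\mathcal C$ fails exactly when one can pass from $f_2$ to $f_4$ by crossing closed edges of $G$.

For $y\in D$, let $\Piv_y$ be the event that $\mathcal C$ holds if all edges at $y$ are declared open, and fails if they are all declared closed. This event does not depend on $h(y)$, on the mark of $y$, or on the variables attached to the edges at $y$.

\begin{proposition}[Pivotal heights]\label{p.piv}
Assume {\rm(V)} and {\rm(D)}. For all $p\in[\tfrac14,\half]$, $q\in[0,1]$ and $y\in D$,
\[
\PP_y\bigl[\Piv_y,\ |h(w)|<L\text{ for all four neighbors $w$ of }y\bigr]\ge\half\,\PP_y[\Piv_y].
\]
\end{proposition}

\begin{proof}
Neighbors outside $D$ have height $0$. Since $4\cdot2\cdot9\eta=\half$, it suffices to prove, for each neighbor $w\in D$ and each sign $\sigma$, that
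\begin{equation}\label{e.nine}
\PP_y[\Piv_y,\ \sigma h(w)\ge L]\le9\eta\,\PP_y[\Piv_y].
\end{equation}

\medskip\noindent{\em The case $\sigma=1$.}
Let $K_1$ and $K_3$ be the open clusters of $s_1$ and $s_3$ in the graph $G$ with $y$ removed. Then $\Piv_y$ is the event that $K_1\ne K_3$ and that $y$ has a neighbor in each of them.

Suppose that one or both of these clusters have been explored. By~\eqref{e.screen}, every tether on an unknown vertex has center at most $0$. Indeed, it comes from a cut edge, from a dead vertex, from $y$, or from outside $D$. Part 2 of Lemma~\ref{l.convex} now shows that
\begin{equation}\label{e.half}
\PP_y[h(w)>0\mid\text{history}]\le\half\quad\text{unless $w$ is in an explored cluster.}
\end{equation}

First explore $K_3$, and call the history $\F_0$. Let $\mathcal A$ be the event that $K_3$ contains a neighbor of $y$ but contains neither $s_1$ nor $w$. It is determined by $\F_0$. On $\mathcal A$, go on to explore $K_1$. By~\eqref{e.half}, Lemma~\ref{l.over} applies, with $\mathcal S=\{w\in K_1,\ h(w)>0\}$. Moreover,
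\[
\mathcal A\cap\mathcal S=\Piv_y\cap\{w\in K_1,\ h(w)>0\}.
\]
Averaging over $\F_0$ gives
\[
\PP_y[\Piv_y,\ w\in K_1,\ h(w)\ge L]\le4\eta\,\PP_y[\Piv_y].
\]
The same bound holds with $K_3$ in place of $K_1$.

Finally, explore both clusters. This determines $\Piv_y$. If $w\notin K_1\cup K_3$, then \eqref{e.half} and~\eqref{e.alternative} bound the conditional probability of $h(w)\ge L$ by $\eta$. The three bounds add up to~\eqref{e.nine}.

\medskip\noindent{\em The case $\sigma=-1$.}
We repeat the argument in the dual graph. For $i=2,4$, let $T_i$ be the set of faces that can be reached from $f_i$ by crossing closed edges of $G$ not incident with $y$. Then $\Piv_y$ is the event that $T_2\ne T_4$ and that each of them contains a face incident with $y$.

To explore $T_i$, start with $f_i$. Whenever a face is found, bisect all its unknown vertices. Then use (Q3) to find the states of its edges not incident with $y$, and add the faces beyond the closed ones. This does not use (Q2).

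Suppose that a vertex $v$ with $h(v)<0$ lies on a face of $T_i$. All edges at $v$ are closed, and at most one of them is incident with $y$. Hence all faces around $v$ belong to $T_i$. This has two consequences. First, if $v=w$, then $T_i$ contains a face incident with $y$. Second, all neighbors of $v$ are known once $T_i$ has been explored.

Thus, after one or both of $T_2,T_4$ have been explored, every tether on an unknown vertex has center at least $0$. By part 2 of Lemma~\ref{l.convex},
\begin{equation}\label{e.half2}
\PP_y[h(w)<0\mid\text{history}]\le\half\quad\text{unless $w$ is known and }h(w)<0 .
\end{equation}

Let $\mathcal B_i$ be the event that $h(w)<0$ and $w$ lies on a face of $T_i$. On $\Piv_y$ at most one of $\mathcal B_2,\mathcal B_4$ occurs. First explore $T_4$. Let $\mathcal A'$ be the event that $f_2\notin T_4$, that $T_4$ contains a face incident with $y$, and that $\mathcal B_4$ fails. On $\mathcal A'$, go on to explore $T_2$. By~\eqref{e.half2}, Lemma~\ref{l.over} applies, with $\mathcal S=\mathcal B_2$. Since $\mathcal A'\cap\mathcal B_2=\Piv_y\cap\mathcal B_2$, we get
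\[
\PP_y[\Piv_y\cap\mathcal B_2,\ h(w)\le-L]\le4\eta\,\PP_y[\Piv_y].
\]
The same bound holds for $\mathcal B_4$. If neither $\mathcal B_2$ nor $\mathcal B_4$ occurs, then after both explorations \eqref{e.half2} and~\eqref{e.alternative} bound the conditional probability of $h(w)\le-L$ by $\eta$. Again~\eqref{e.nine} follows.
\end{proof}

\subsection{Removing the vertices of height zero}

We now raise $q$ from $0$ to $1$, which kills all vertices of height $0$ in $D$, and compensate by lowering $p$. The loss is small because a pivotal vertex is about as likely to take any one of the heights $1,\dots,N$ as the height $0$.

\begin{proof}[Proof of Theorem~\ref{t.gap}]
Let $\Theta(p,q)=\PP[\mathcal C]$. The event $\mathcal C$ is decreasing in the marks and in the flags. The mark of $y$ can be pivotal only if $h(y)=0$ and $\Piv_y$ holds. So Russo's formula gives
\begin{equation}\label{e.russo}
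-\partial_q\Theta\le\sum_{y\in D}\PP[\Piv_y,\ h(y)=0],\qquad
-\partial_p\Theta=\sum_{e\in G}\PP[\text{the flag of $e$ is pivotal}].
\end{equation}

Fix $y\in D$. Let $\mathcal E_y$ be the event that $\Piv_y$ holds and $|h(w)|<L$ for every neighbor $w$ of $y$. Like $\Piv_y$, it does not depend on $h(y)$ or on the variables at $y$. On $\mathcal E_y$, \eqref{e.L} gives
\begin{equation}\label{e.flat}
V\bigl(|h(w)|+N+1\bigr)\le V\bigl(h(w)\bigr)+1
\end{equation}
for each neighbor $w$. Let $1\le j\le N$. Changing $h(y)$ from $0$ to $j$ then increases the energy by at most $4$. Together with Proposition~\ref{p.piv}, this gives
\begin{equation}\label{e.raise}
\PP[\mathcal E_y,\ h(y)=j]\ge e^{-4}\,\PP[\mathcal E_y,\ h(y)=0]\ge\half e^{-4}\,\PP[\Piv_y,\ h(y)=0].
\end{equation}

Suppose that $\mathcal E_y$ holds and $h(y)=j$, and let $w$ be an alive neighbor of $y$. By convexity and~\eqref{e.flat},
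\[
V(h(w))-V(h(w)-j)\le V(h(w)+j)-V(h(w))\le1 .
\]
Using~\eqref{e.flat} once more, we get $\delta_{yw}\le2$. So with conditional probability at least $e^{-8}$, every edge $e$ from $y$ to an alive neighbor has $u_e\le e^{-\delta_e}$.

Assume that this happens. The events considered so far are independent of the flags at $y$. If all edges of $G$ at $y$ are flagged, then they are all closed, and $\mathcal C$ fails. If none is flagged, then all those leading to alive neighbors are open. In that case $\mathcal C$ holds, since an edge to a dead vertex is of no use for a connection. Hence, for some configuration of the flags at $y$, one of these flags is pivotal. Each configuration has probability at least $4^{-4}$. Summing~\eqref{e.raise} over $j$, we obtain
\[
\sum_{e\ni y}\PP[\text{the flag of $e$ is pivotal}]\ge\half\,4^{-4}e^{-12}N\,\PP[\Piv_y,\ h(y)=0].
\]

Now sum over $y$, which counts each edge at most twice. Since $N\ge4^6e^{12}$, \eqref{e.russo} gives
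\[
-\partial_p\Theta\ge4^{-5}e^{-12}N\,(-\partial_q\Theta)\ge4\,(-\partial_q\Theta).
\]
Therefore $q\mapsto\Theta(\half-\tfrac q4,q)$ is nondecreasing on $[0,1]$, and $\Theta(\tfrac14,1)\ge\Theta(\half,0)$. The right side is the crossing probability for the reflection percolation. When $q=1$, every alive vertex of $D$ has height at least $1$. This proves the theorem.
\end{proof}

\section{From the gap to delocalization}\label{s.deloc}

In this section we assume (V), and ``open'' refers to the reflection percolation. In Sections~\ref{ss.sym}--\ref{ss.arcs} we suppose that there is a translation invariant Gibbs measure of finite energy, and derive a contradiction.

\subsection{A symmetric localized state}\label{ss.sym}

\begin{proposition}\label{p.sym}
There is an extremal Gibbs measure $\mu$ that is invariant under all automorphisms of $\Z^2$, and under $h\mapsto2a-h$ for some $a\in\{0,\half\}$.
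\end{proposition}

\begin{proof}
We use the standard facts about ergodic and extremal decompositions from~\cite{Ge}. Choose an ergodic component of the given measure that has finite energy. Its increments are integrable, because $V$ grows at least linearly. They have mean zero, because $h$ itself is stationary. So its gradient has the law $\nu$ described in Theorem~\ref{t.sheffield}. Since $\nu$ is extremal, almost every extremal component also has gradient law $\nu$. Let $\mu$ be such a component.

Suppose that $\mu'$ is another extremal Gibbs measure with gradient law $\nu$. Couple samples from $\mu$ and $\mu'$ so that their gradients agree. They differ by a random integer, which takes some value $k$ with positive probability. Then $\mu'$ is not singular to the shifted measure $\mu+k$. Distinct extremal Gibbs measures are mutually singular, so $\mu'=\mu+k$.

By uniqueness, $\nu$ is invariant under the automorphisms of $\Z^2$ and under $h\mapsto-h$. Thus each automorphism $\phi$ maps $\mu$ to $\mu+k(\phi)$, where $k(\cdot)$ is a homomorphism into $\Z$. The automorphism group is generated by reflections, so $k(\cdot)=0$. Similarly, $h\mapsto-h$ maps $\mu$ to an integer shift of itself. Hence $\mu$ is symmetric about some $a\in\half\Z$, and an integer shift makes $a\in\{0,\half\}$.
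\end{proof}

Being extremal, $\mu$ is a limit of convex models, and so it is positively associated. It is also tail trivial, and hence mixing. Lemma~\ref{l.circuits} therefore applies to the reflection percolation under $\mu$, and also to the set of edges with $h\ge1$ at both ends.

\begin{lemma}\label{l.perc}
Under $\mu$, the set $\{h\ge1\}$ almost surely has no infinite component, while the reflection percolation has an infinite cluster with positive probability.
\end{lemma}

\begin{proof}
By the symmetries of $\mu$, a left-right crossing of $\Lambda_n$ in $\{h\ge1\}$ is as likely as a top-bottom crossing in $\{h\le2a-1\}$. These events are disjoint, so each has probability at most $\half$. The first claim now follows from Lemma~\ref{l.circuits}.

For the second, reveal the heights outside $\Lambda_{R-1}$. Explore, inside $\Lambda_R$, the cluster of the alive vertices of $\Lambda_R\smallsetminus\Lambda_{R-1}$. Since there are no marks, dead vertices have height at most $-1$. By~\eqref{e.screen}, all tethers on unknown vertices have centers at most $-\half$ at the end. If the origin is not in the cluster, part 2 of Lemma~\ref{l.convex} gives
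\[
\EE\bigl[\arctan(h(0)+\half)\bigm|\text{history}\bigr]\le0 .
\]
On the other hand, $\EE[\arctan(h(0)+\half)]>\EE[\arctan(h(0)-a)]=0$. So the origin is in the cluster with a probability that is bounded below uniformly in $R$.
\end{proof}

\subsection{Passing to zero boundary values}

Set $\epsilon=10^{-7}$. By Lemmas~\ref{l.perc} and~\ref{l.circuits}, we may fix $n$ so that, with $\mu$-probability at least $1-\epsilon$, an infinite open path starts in $\Lambda_n$ and an open circuit in $\Lambda_{4n}\smallsetminus\Lambda_n$ surrounds $\Lambda_n$. Let $\mathcal O$ be the event that such a circuit exists.

For a domain $D\supset\Lambda_{4n}$ and $I\subset\partial D$, write $\Lambda_n\leftrightarrow I$ if an open path starts in $\Lambda_n$, stays in $D$ until its last step, and ends with an edge of $I$.

\begin{lemma}\label{l.flat}
There is a domain $D\supset\Lambda_{4n}$ such that, under $\mu_D$,
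\[
\PP[\mathcal O,\ \Lambda_n\leftrightarrow\partial D]\ge1-2\epsilon .
\]
\end{lemma}

\begin{proof}
Sample $h$ from $\mu$, and let $R$ be large. Let $W$ be the set of vertices of $\Lambda_R$ that are joined to $\Lambda_R\smallsetminus\Lambda_{R-1}$ by a path in $\Lambda_R$ on which $h\ge1$. Remove $W$ and its neighbors from $\Lambda_{R-1}$, and let $D_R$ be the component of the origin in what remains.

By Lemma~\ref{l.perc}, $D_R\supset\Lambda_{4n}$ with probability tending to $1$ as $R\to\infty$. In that case $D_R$ is a domain, because the removed vertices are connected to the complement of $\Lambda_{R-1}$. Every vertex outside $D_R$ with a neighbor in $D_R$ has height at most $0$. Moreover, the event $\{D_R=D\}$ is determined by the heights outside $D$.

Condition on $D_R=D\supset\Lambda_{4n}$ and on the heights outside $D$. By part 2 of Lemma~\ref{l.convex}, we may couple $h$ with a sample $h'$ from $\mu_D$ so that $h\le h'$ in $D$. Use the same edge variables for both. Every edge inside $D$ that is open for $h$ is then open for $h'$. An edge of $\partial D$ that is open for $h$ has outer height exactly $0$, so it too is open for $h'$.

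Hence, if $h$ satisfies $\mathcal O$ and has an infinite open path from $\Lambda_n$, then $h'$ satisfies $\mathcal O$ and $\Lambda_n\leftrightarrow\partial D$. For large $R$, averaging over $D_R$ shows that some $D$ has the required property.
\end{proof}

\subsection{Four arcs}\label{ss.arcs}

\begin{proof}[Proof of Theorem~\ref{t.gibbs}]
Take $D$ from Lemma~\ref{l.flat}, and work under $\mu_D$. For $I\subset\partial D$, let $r(I)$ be the probability that $\Lambda_n\leftrightarrow I$ fails. Then $r(\partial D)\le2\epsilon$. By positive association,
\begin{equation}\label{e.fkg}
r(I\cup J)\ge r(I)\,r(J).
\end{equation}

Consider an edge $e\in\partial D$ with inner endpoint $z$. It is closed if $h(z)<0$. If $h(z)=0$, it is closed with probability $\half e^{-V(1)}>1/6$. Since the law of $h(z)$ is symmetric, $r(\{e\})\ge1/6$.

Go around $\partial D$, and let $I_1,I_2,I_3$ be successive arcs, each as short as possible subject to $r(I_i)\le1/10$. By minimality and~\eqref{e.fkg}, $r(I_i)\ge1/60$. We cannot run out of edges while doing this, for then~\eqref{e.fkg} would give $r(\partial D)\ge60^{-3}>2\epsilon$. The remaining arc $I_4$ satisfies
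\[
r(I_4)\le60^3\cdot2\epsilon\le1/10 .
\]
In particular, it is nonempty.

On $\mathcal O$, all open paths from $\Lambda_n$ to $\partial D$ meet the same open circuit. So there is an open crossing from $I_1$ to $I_3$ with probability at least $1-\tfrac2{10}-2\epsilon>\half$. The same holds for $I_2$ and $I_4$.

By Theorem~\ref{t.gap}, with probability greater than $\half$ there is a crossing from $I_1$ to $I_3$ with $h\ge1$ at its vertices in $D$. By the same theorem and the symmetry $h\mapsto-h$, with probability greater than $\half$ there is a crossing from $I_2$ to $I_4$ with $h\le-1$ at its vertices in $D$. Two such crossings would have to share a vertex of $D$. This is a contradiction.
\end{proof}

\subsection{Back to finite boxes}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $H$ denote the sum in~\eqref{e.weight} for $D=\Lambda_R$. The zero function has weight $1$. Keeping only the edges of a spanning forest rooted outside $\Lambda_R$, we find that under $\mu_{\Lambda_R}$,
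\[
\EE\bigl[e^{H/2}\bigr]\le\sum_he^{-H(h)/2}\le\Bigl(\sum_{t\in\Z}e^{-V(t)/2}\Bigr)^{|\Lambda_R|}.
\]
By Jensen's inequality, the mean energy per edge is bounded uniformly in $R$.

Let $\nu_R$ be the law of $h(x+\cdot)$, where $x$ is uniform in $\Lambda_R$. Suppose that $\nu_R[|h(0)|\le K]\ge c>0$ along a subsequence. Pass to a further subsequence along which $\nu_R$ converges on the compact space $(\Z\cup\{\pm\infty\})^{\Z^2}$. The limit is translation invariant, and gives probability at least $c$ to $\{|h(0)|\le K\}$.

By the energy bound, the increments are tight. Hence, in the limit, either all heights are finite or none is. Condition the limit on the first alternative, which is a translation invariant event of positive probability. The Gibbs property passes to the limit, since cylinder events that specify finite heights are both open and closed. The energy is finite by Fatou's lemma. We have obtained a translation invariant Gibbs measure of finite energy, contrary to Theorem~\ref{t.gibbs}.
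\end{proof}

\section{Final remarks}

The proof gives no rate of divergence, although the variance of $h(0)$ under $\mu_{\Lambda_R}$ is expected to be of order $\log R$. It also says nothing about uniform $m$-Lipschitz functions on $\Z^2$ for small $m$.

Section~\ref{s.gap} uses only planarity and a bound on the degrees, with constants depending on that bound. The symmetries of $\Z^2$ enter through Theorems~\ref{t.sheffield} and~\ref{t.rsw}. We expect Theorem~\ref{t.gibbs} to hold on every doubly periodic planar graph, with $M$ depending on the graph, but we have not proved this.

\end{document}
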